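# Eymard's factorization problem and invariant subspaces of $\ell^p$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $1<p<\infty$, $p\ne2$. We prove that every element of the Figà-Talamanca–Herz algebra $A_p(G)$ is a single convolution if and only if the locally compact group $G$ is finite or noncompact. This solves a problem of Eymard. For $1<p<2$, the method gives shift-invariant subspaces of $\ell^p$ of every index. It also gives a sequence in $\ell^p(\mathbb Z)$ whose Fourier transform is continuous and zero-free, but whose translates do not span, answering a question of Lev and Olevskii. Finally, we prove a conjecture of Monod and Petersen on $\ell^p$-dimension.

## 1. Results

Throughout, $1<p<\infty$, $1/p+1/q=1$, and $G$ is a locally compact group with a left Haar measure. Put $\check f(t)=f(t^{-1})$. For $f\in L^p(G)$ and $g\in L^q(G)$, write
$$[f,g](t)=(g*\check f)(t)=\int_G f(t^{-1}r)g(r)\,dr .$$
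The Banach space $A_p(G)\subset C_0(G)$ consists of the sums $u=\sum_n[f_n,g_n]$ with $\sum_n\|f_n\|_p\|g_n\|_q<\infty$. Its norm, written $\|u\|$ without a subscript, is the infimum of the latter sums.

### Factorization

Eymard [6] proved that one term always suffices when $p=2$. He asked whether the same holds for other $p$ [7, 9.2]. Runde [14] records the problem as open, and I know of no infinite group for which it had been decided.

**Theorem A.** *Let $p\neq2$. Every $u\in A_p(G)$ has the form $[f,g]$ if and only if $G$ is finite or noncompact. If $G$ is noncompact, then*
$$\|u\|=\inf\{\|f\|_p\|g\|_q:\ u=[f,g]\}.$$

### The shift

Let $S$ be the right shift on $\ell^p(\mathbb Z)$. Identify $\ell^p(\mathbb N_0)$ with the space $\ell^p_A$ of power series with $p$-summable coefficients. The *index* of a closed $S$-invariant subspace $M\subset\ell^p_A$ is $\dim M/SM$.

For $p=2$ the index is at most one, by Beurling's theorem. Abakumov and Borichev [1] proved that every index occurs when $p>2$; see [2] for a recent account. To my knowledge, no subspace of index greater than one was known for $1<p<2$, where $\ell^p_A\subset H^2$.

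For $1<p<2$, Lev and Olevskii [11] disproved Wiener's conjecture that the zeros of the Fourier transform determine whether the translates of a sequence span $\ell^p(\mathbb Z)$. They asked [11, §7] whether the translates must at least span when the Fourier transform is continuous and has no zeros.

**Theorem B.** *Let $1<p<2$ and $\varepsilon>0$. There are $F_1,F_2,\ldots\in\ell^p_A$, continuous on the closed disc and satisfying $|F_i-1|<\varepsilon$ there, such that:*

1. *any $n$ of the $F_i$, where $1\le n\le\infty$, generate an invariant subspace of index $n$;*
2. *for each $i$, the span of $\{S^nF_i:n\in\mathbb Z\}$ is not dense in $\ell^p(\mathbb Z)$.*

*Moreover, there is an invariant subspace $M\subset\ell^p_A$ with the following property. Every operator on $\ell^p$ of spectral radius less than $1$ is similar to the operator induced by $S$ on $M/M'$, for some invariant subspace $M'\subset M$.*

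### Thin exhaustions

Let $G$ be discrete. A *thin exhaustion* of $\ell^p(G)$ is an increasing sequence of closed left-invariant subspaces $E_n$ with dense union, for which some closed left-invariant subspace $F\ne0$ satisfies $F\cap E_n=0$ for all $n$.

Von Neumann dimension excludes this for $p=2$, and Gaboriau asked about other $p$. Monod and Petersen [12] constructed thin exhaustions when $p>2$ and $G$ has an infinite elementary amenable subgroup. They conjectured that thin exhaustions exist for every infinite group when $p>2$.

**Theorem C.** *For every infinite discrete group $G$ and every $p\neq2$, the space $\ell^p(G)$ has a thin exhaustion.*

For amenable $G$ and $1<p<2$, this contradicts the positive answer to Gaboriau's question stated by Gournay [9]. I have not traced the discrepancy to a particular step of [9]. The case $G=\mathbb Z$ already exhibits it, and its proof in Sections 2–4 is elementary.

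### Method

The starting point is an idea used by Limani [10]: a perturbation that is large in $\ell^2$ can be negligible in $\ell^q$ for $q>2$. This yields simultaneous approximation, in the tradition of Kahane–Katznelson and Khrushchev, in which one sequence has unrelated limits in two different senses.

We prove a bilinear version: one can have $[a_n,b_n]\to[a,b]$ while $[a_n,y]\to0$ and $[x,b_n]\to0$. For $p<2$, the gap between $\ell^2$ and $\ell^q$ gives the first two limits directly. The third needs a further estimate, which is (2.3) for the integers.

The passage to exact equations follows Scott Brown's method [4], as developed for Hilbert space operators in [3]. The last assertion of Theorem B is modelled on the dilation theorems of [3].

## 2. Bilinear simultaneous approximation

**Proposition 1.** *Let $G$ be noncompact and $p\ne2$. Let $a,b\in C_c(G)$, let $X\subset L^p$ and $Y\subset L^q$ be finite, let $K\subset G$ be compact, and let $\varepsilon>0$. There are $a',b'\in C_c(G)$, vanishing on $K$, such that $\|a'\|_p=\|a\|_p$, $\|b'\|_q=\|b\|_q$, and*
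$$\|[a',b']-[a,b]\|<\varepsilon,\qquad \|[a',y]\|<\varepsilon\ \ (y\in Y),\qquad \|[x,b']\|<\varepsilon\ \ (x\in X).$$

Since $[f,g]^\vee=[g,f]$, the map $u\mapsto\check u$ is an isometry from $A_p$ onto $A_q$. In proving Proposition 1 we may therefore assume
$$p<2<q,\qquad \kappa:=\frac1p-\frac1q=1-\frac2q>0.$$
We may also take $X$ and $Y$ from any dense subsets. We treat $G=\mathbb Z$ here and general groups in Section 5.

*Proof for $G=\mathbb Z$.* Assume that the elements of $X$ and $Y$ are finitely supported. Directly from the definition,
$$\|u\|\le\|u\|_q,\qquad \|\phi*u\|\le\|\phi\|_1\|u\|. \tag{2.1}$$
For positive integers $N,D$, put
$$E=\{3^kD:1\le k\le N\},\qquad \alpha=N^{-1/p}1_E,\qquad\beta=N^{-1/q}1_E .$$
The sums $\sum_k\epsilon_k3^k$ with $\epsilon_k\in\{0,\pm1\}$ are distinct. Hence
$$\|\check\alpha\|_q=N^{-\kappa},\qquad \|[\alpha,\beta]-\delta_0\|_q\le N^{-\kappa}. \tag{2.2}$$
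Although $\|\beta\|_q=1$, we claim that, uniformly in $D$,
$$\|\beta\|\to0\qquad(N\to\infty). \tag{2.3}$$

Fix $m$, and let $E_m$ be the set of sums of $m$ distinct elements of $E$. Let $B_j$ be the set of signed sums of $2j+1$ distinct elements of $E$ with exactly $j$ minus signs. Then $B_0=E$ and $|B_j|\le N^{2j+1}$. Counting the elements that cancel gives
$$[1_{E_m},1_{E_{m+1}}]=\sum_{j=0}^m\binom{N-2j-1}{m-j}1_{B_j}.$$
Isolate the term $j=0$ and apply (2.1) to the others:
$$\binom{N-1}{m}\|1_E\|\le\binom Nm^{1/p}\binom N{m+1}^{1/q}+\sum_{j=1}^mN^{m+1/q-j\kappa}.$$
Thus $\limsup_N\|\beta\|\le(m+1)^{-1/q}$. Since $m$ is arbitrary, (2.3) follows.

Set $a'=a*\alpha$ and $b'=b*\beta$. Then
$$[a',b']=[a,b]*[\alpha,\beta],\qquad [a',y]=[a,y]*\check\alpha,\qquad [x,b']=[x,b]*\beta .$$
By (2.1)–(2.3), the three required inequalities hold for large $N$ and all $D$. For large $D$, the translates making up $a'$, and likewise $b'$, are disjoint and avoid $K$. This gives the remaining assertions. ∎

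## 3. Solving systems of convolution equations

In this section $G$ is noncompact and $p\neq2$.

**Lemma 2.** *Let $u\in A_p(G)$ and $\lambda,\mu>0$ satisfy $\|u\|<\lambda\mu$. Let $X,Y,K,\varepsilon$ be as in Proposition 1. There are $a,b\in C_c(G)$, vanishing on $K$, with $\|a\|_p\le\lambda$, $\|b\|_q\le\mu$ and*
$$\|[a,b]-u\|<\varepsilon,\qquad\|[a,y]\|<\varepsilon\ \ (y\in Y),\qquad\|[x,b]\|<\varepsilon\ \ (x\in X).$$
*If $G=\mathbb Z$, the supports can be taken in $\mathbb N_0$. If also $p<2$, we can require $|\sum_n a(n)z^n|<\varepsilon$ for $|z|\le1$.*

*Proof.* Choose $a_l,b_l\in C_c(G)$, $1\le l\le L$, such that $\|u-\sum_l[a_l,b_l]\|<\varepsilon/2$ and, after rescaling,
$$\|a_l\|_p=\lambda c_l^{1/p},\qquad \|b_l\|_q=\mu c_l^{1/q},\qquad \sum_l c_l\le1.$$
Apply Proposition 1 to these pairs in turn, with tolerance $\varepsilon/(2L^2)$. Each time, add the earlier $a_k'$ to $X$, the earlier $b_k'$ to $Y$, and their supports to $K$. The sums $a=\sum a_l'$ and $b=\sum b_l'$ have disjointly supported terms, and so satisfy the first assertion.

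On $\mathbb Z$, translating $a$ and $b$ together changes none of the norms involved. The supports can therefore be moved arbitrarily far to the right.

Now let $G=\mathbb Z$ and $p<2$. For independent random signs $\sigma_0,\dots,\sigma_{R-1}$, put
$$\alpha=R^{-1/p}\sum_k\sigma_k\delta_{kD},\qquad\beta=R^{-1/q}\sum_k\sigma_k\delta_{kD}.$$
For fixed $n\ne0$, the products $\sigma_k\sigma_{k+n}$ are independent signs. The Khinchin and Salem–Zygmund inequalities give, respectively,
$$\mathbb E\|[\alpha,\beta]-\delta_0\|_q^q\le C_qR^{1-q/2},\qquad 
\mathbb E\max_{|z|\le1}\Big|\sum_n\alpha(n)z^n\Big|\le CR^{1/2-1/p}\sqrt{\log R}.$$
Fix $R$ and the signs so that both quantities are as small as needed. Neither depends on $D$.

As $D\to\infty$, we have $\|f*\alpha\|_p\to\|f\|_p$ and $\|g*\beta\|_q\to\|g\|_q$ for all $f\in\ell^p$ and $g\in\ell^q$. Dominated convergence in the series defining $v\in A_p(\mathbb Z)$ gives
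$$\limsup_D\|v*\check\alpha\|\le\|v\|,\qquad \limsup_D\|v*\beta\|\le\|v\|.$$
For large $D$, the pair $(a*\alpha,b*\beta)$, translated to the right, thus has all the required properties. ∎

**Proposition 3.** *Let $\emptyset\ne I\subset\mathbb N_0^2$. For $(i,j)\in I$, let $u_{ij}\in A_p(G)$, $x_{ij}\in L^p$, $y_{ij}\in L^q$ and $\lambda_{ij},\mu_{ij}>0$. Suppose that the $x_{ij}$ and $y_{ij}$ take only finitely many values, that*
$$\|u_{ij}-[x_{ij},y_{ij}]\|+\|x_{ij}\|_p+\|y_{ij}\|_q<\lambda_{ij}\mu_{ij}, \tag{3.1}$$
*and that $\lambda_i=\sum_j\lambda_{ij}$ and $\mu_j=\sum_i\mu_{ij}$ are finite. Then there are $f_i,g_j$ with $\|f_i\|_p\le\lambda_i$, $\|g_j\|_q\le\mu_j$ and*
$$[x_{ij}+f_i,\ y_{ij}+g_j]=u_{ij}\qquad((i,j)\in I).$$
*The $f_i$ are disjointly supported, as are the $g_j$. If $G=\mathbb Z$ and $p<2$, the $f_i$ can be taken in $\ell^p_A$, continuous on the closed disc, and of modulus less than any prescribed $\varepsilon>0$ there.*

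*Proof.* For $\iota\in I$, choose positive numbers $\theta_{\iota,0},\theta_{\iota,1},\dots$ with sum $1$ such that the left side of (3.1) is less than $\theta_{\iota,0}^2\lambda_\iota\mu_\iota$.

Start with all $f_i=g_j=0$, and visit the elements of $I$ in a sequence containing each of them infinitely often. Denote the current errors by
$$\rho_{ij}=u_{ij}-[x_{ij}+f_i,y_{ij}+g_j].$$
We maintain the following inequalities after $n$ steps:
$$\begin{aligned}
\|\rho_\iota\|&<\theta_{\iota,r}^2\lambda_\iota\mu_\iota&&\text{if $\iota$ has been visited $r\ge1$ times},\\
\|\rho_\iota\|+2^{-n}(\|x_\iota\|_p+\|y_\iota\|_q)&<\theta_{\iota,0}^2\lambda_\iota\mu_\iota&&\text{if $\iota$ is unvisited}.
\end{aligned}\tag{3.2}$$

Suppose step $n+1$ visits $\iota=(i,j)$, which has been visited $r\ge0$ times before. Apply Lemma 2 to $\rho_\iota$, with bounds $\theta_{\iota,r}\lambda_\iota$ and $\theta_{\iota,r}\mu_\iota$, a small tolerance $\eta$, and the finite sets
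$$X=\{x_{i'j}+f_{i'}:(i',j)\in I\},\qquad Y=\{y_{ij'}+g_{j'}:(i,j')\in I\}.$$
Let $K$ contain all supports used so far. Add the resulting $a$ to $f_i$ and $b$ to $g_j$.

The new $\rho_\iota$ has norm less than $3\eta$. The other errors in row $i$ and column $j$ change by less than $\eta$, and the rest do not change.

All but finitely many pairs $(i,j')$ are unvisited and have $g_{j'}=0$. For these the change is $-[a,y_{ij'}]$. Since $y_{ij'}$ takes finitely many values, this has norm at most $2^{-n-1}\|y_{ij'}\|_q$ once $\eta$ is small. Column $j$ is treated in the same way. Only finitely many strict inequalities remain, so (3.2) persists for small $\eta$.

The norms of the increments of $f_i$ and $g_j$ sum to at most $\lambda_i$ and $\mu_j$. Hence these vectors converge, and every error tends to zero by (3.2). For the last assertion, use the last part of Lemma 2 with tolerances whose sum is less than $\varepsilon$. ∎

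## 4. Applications

**Proof of Theorem A for finite or noncompact $G$.** If $G$ is finite, then $u=[\delta_e,u]$ with counting measure. If $G$ is noncompact, apply Proposition 3 to one equation, with $x=y=0$ and any $\lambda\mu>\|u\|$. Infinite compact groups are treated in Section 6. ∎

**Proof of Theorem B.** With the bilinear pairing, $[f,g](n)=\langle S^nf,g\rangle$. Apply Proposition 3 with $I=\mathbb N^2$ and
$$u_{ij}=\delta_{ij}\delta_0,\quad x_{ij}=\delta_0,\quad y_{ij}=0,\quad\lambda_{ij}=2^{1+i-j},\quad\mu_{ij}=2^{1+j-i}.$$
The functions $F_i=1+f_i$ have the stated regularity, and
$$\langle S^nF_i,g_j\rangle=\delta_{ij}\delta_{n0}\qquad(n\in\mathbb Z).$$
For $j\neq i$, the nonzero functional $g_j$ annihilates every translate of $F_i$. This proves (2).

Let $M_J$ be the invariant subspace generated by $\{F_i:i\in J\}$. Every $g_j$ annihilates $SM_J$, so these $F_i$ are linearly independent modulo $SM_J$. If $J$ is finite, then $SM_J+\operatorname{span}\{F_i:i\in J\}$ is closed and invariant, and hence equals $M_J$. This proves (1).

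For the last assertion, keep the same $u_{ij}$, but take $x_{ij}=y_{ij}=0$ and $\lambda_{ij}=\mu_{ij}=2^{1-|i-j|}$. Each of the resulting sequences $(f_i)$ and $(g_j)$ is bounded and disjointly supported. Therefore
$$W(c_i)=\sum_i c_if_i,\qquad Ph=(\langle h,g_j\rangle)_j$$
define bounded operators $W:\ell^p\to\ell^p_A$ and $P:\ell^p(\mathbb Z)\to\ell^p$. They satisfy $PS^nW=\delta_{n0}\,\mathrm{Id}$ for $n\in\mathbb Z$.

Let $M$ be the invariant subspace generated by the $f_i$. If $T$ has spectral radius less than $1$, the series $P_T=\sum_{k\ge0}T^kPS^{-k}$ converges in norm, and $P_TS^nW=T^n$ for $n\ge0$. Thus $P_T$ maps $M$ onto $\ell^p$, and $P_TS=TP_T$ on $M$. Take $M'=M\cap\ker P_T$. ∎

**Proof of Theorem C.** Apply Proposition 3 with $I=\{(i,j):0\le i\le j,\ j\ge1\}$ and
$$u_{ij}=0,\quad x_{ij}=\delta_e,\quad y_{0j}=-\delta_e,\quad y_{ij}=0\ \ (i\ge1),\quad\lambda_{ij}=2^{-j-1},\quad\mu_{ij}=2^{j+3}.$$
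Put $h_i=\delta_e+f_i$. Since $\lambda_0=1/2$ and $\lambda_i=2^{-i}$ for $i\ge1$, we have $h_0\ne0$ and $h_i\to\delta_e$. Define
$$E_n=\{h:[h,g_j]=0\text{ for all }j\ge n\},\qquad F=\{h:[h,g_j-\delta_e]=0\text{ for all }j\ge1\}.$$
These subspaces are closed and left-invariant, with $h_0\in F$ and $h_n\in E_n\subset E_{n+1}$. The closure of $\bigcup E_n$ is invariant and contains $\delta_e$, so it is $\ell^p(G)$. If $h\in F\cap E_n$, then $\check h=[h,\delta_e]=0$. ∎

## 5. Proposition 1 for arbitrary noncompact groups

Assume $p<2$. By density, we may suppose that each element of $X\cup Y$ has the form $\psi*\check\phi$ with $\psi,\phi\in C_c(G)$. We shall use the identities
$$[\psi*\check\phi,g]=[\psi,g*\phi],\qquad [f,\psi*\check\phi]=[f*\phi,\psi]. \tag{5.1}$$

### 5.1. Translations

Suppose first that the modular function $\Delta$ is nontrivial. Put
$$a'(r)=\Delta(s)^{1/p}a(rs),\qquad b'(r)=\Delta(s)^{1/q}b(rs).$$
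The norms $\|a\|_p$, $\|b\|_q$ and the function $[a,b]$ are unchanged. As $\Delta(s)\to\infty$, the supports leave $K$ and $\|a'\|_1,\|b'\|_1\to0$. The proposition follows from (5.1).

From now on $G$ is unimodular. Let $\mathcal Z\subset L^2(G)$ be the space of conjugation-invariant functions. Call a compact, symmetric, conjugation-invariant neighbourhood of $e$ an *invariant neighbourhood*.

If $\mathcal Z\neq0$, the sets
$$\{t:\|\delta_t*z-z\|_2\le\eta\},\qquad z\in\mathcal Z,\quad \|z\|_2=1,\quad 0<\eta\le1,$$
are invariant neighbourhoods. Their intersection $H$ is a compact normal subgroup. By compactness, every open set containing $H$ contains an invariant neighbourhood. Let $\omega$ be the Haar probability measure of $H$; it is central. If $\mathcal Z=0$, put $\omega=0$.

**Lemma 4.** *Let $\xi_k,\phi_k\in C_c(G)$, $1\le k\le n$, with $\xi_k*\omega=0$. Outside any compact set there are elements $s$ for which all $\xi_k*\delta_s*\phi_k$ are arbitrarily small in both $L^p$ and $L^q$.*

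*Proof.* The $L^1$ and $L^\infty$ norms are bounded independently of $s$, so it suffices to treat $L^2$. With $\xi^*(t)=\overline{\xi(t^{-1})}$, we have
$$\Phi(s):=\sum_k\|\xi_k*\delta_s*\phi_k\|_2^2=\sum_k\langle\delta_s*\phi_k*\phi_k^**\delta_{s^{-1}},\ \xi_k^**\xi_k\rangle_{L^2} .$$
Every $z\in\mathcal Z$ satisfies $z*\omega=z$, so $\xi_k^**\xi_k\perp\mathcal Z$. Thus $\Phi(s)=\langle\pi(s)v,w\rangle$, where $\pi$ is a unitary representation and $w$ is orthogonal to its invariant vectors.

The element of least norm in the closed convex hull of $\pi(G)w$ is invariant, hence zero. Choose a convex combination with $\|\sum_l c_l\pi(t_l^{-1})w\|_2<\eta$. For every $s$ we then have $\sum_l c_l\Phi(t_ls)\le\eta\|v\|_2$, so some $\Phi(t_ls)$ is at most $\eta\|v\|_2$. Take $s$ outside a large compact set. ∎

If $\mathcal Z=0$, Lemma 4 and (5.1) prove the proposition with $a'=a*\delta_s$ and $b'=b*\delta_s$. We may therefore assume $\mathcal Z\ne0$.

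### 5.2. Reduction to finitely supported measures

The elements with relatively compact conjugacy class form a normal subgroup $B$. It is open, since it contains every invariant neighbourhood. If $B$ is compact, put $U=B$. Otherwise let $U$ be any invariant neighbourhood. Normalize Haar measure so that $|U|=1$.

For a finitely supported measure $\nu$, define
$$\|\nu\|_{(r)}=\big\|1_U*|\nu|\big\|_r .$$
Since $1_U$ is central and symmetric, $\|\check\nu\|_{(r)}=\|\nu\|_{(r)}$. Covering the support of $\phi\in C_c(G)$ by translates of $U$ gives
$$\|\phi*\delta_s*\nu\|_r\le C_\phi\|\nu\|_{(r)}\qquad(s\in G). \tag{5.2}$$
If $\nu$ is a sum of $n$ unit point masses, at most $M$ of which lie in any one translate of $U$, then interpolation between $L^1$ and $L^\infty$ gives
$$\|\nu\|_{(r)}\le n^{1/r}M^{1-1/r}. \tag{5.3}$$

**Lemma 5.** *Let $Q\subset G$ be compact, let $b_1\in C_c(G)$ satisfy $b_1*\omega=b_1$, and let $\eta>0$. There are finitely supported measures $\alpha,\beta,\gamma,\zeta$ such that:*

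- *(a) $\|\alpha\|_{\ell^p}=\|\beta\|_{\ell^q}=1$, and the sets $Qt$, for $t\in\operatorname{supp}\alpha=\operatorname{supp}\beta$, are disjoint;*
- *(b) $\|\alpha\|_{(q)}<\eta$ and $\|\beta*\check\alpha-\delta_e\|_{(q)}<\eta$;*
- *(c) $\|\gamma\|_{(q)}\|\zeta\|_{(p)}<\eta$ and $\|b_1*(\beta-\gamma*\check\zeta)\|_q<\eta$.*

We first deduce Proposition 1. Let $Q$ contain the supports of $a$ and $b$. Put $b_1=b*\omega$, $b_0=b-b_1$, and
$$a'=a*\alpha*\delta_s,\qquad b'=b*\beta*\delta_s.$$
The norms are preserved by (a). We have
$$\begin{aligned}
{}[a',b']-[a,b]&=[a,\ b*(\beta*\check\alpha-\delta_e)],\\
[a',y]&=[a,\ y*\delta_{s^{-1}}*\check\alpha],\\
[x,b']&=[x*\delta_{s^{-1}}*\zeta,\ b_1*\gamma]+[x,\ b_1*(\beta-\gamma*\check\zeta)*\delta_s]+[x,\ b_0*\beta*\delta_s].
\end{aligned}$$
By (5.2), every term on the right except the very last has norm $O(\eta)$, uniformly in $s$. Since $(b_0*\beta)*\omega=0$, Lemma 4 and (5.1) make the last term small for all $x\in X$, with $s$ so far out that $a'$ and $b'$ vanish on $K$. It remains to prove Lemma 5.

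### 5.3. Counting words

Fix $L$. Every sequence $(t_i)$ with $t_i^{-1}t_j\notin U^4$ for $i\ne j$ has a subsequence $(s_i)$ with the following property.

**(R)** *If some index occurs exactly once in a word of length at most $L$ in the $s_i^{\pm1}$, then the value of the word is not in $U^2$.*

To see this, colour each increasing $L$-tuple by the set of words of length at most $L$, in $L$ variables, whose value at that tuple lies in $U^2$. Pass to a homogeneous subsequence by Ramsey's theorem, and keep every second term.

Suppose $vs^{\pm1}v'\in U^2$ violates (R), where the letter $s$ does not occur in $v$ or $v'$. Let $s'$ be the discarded term following $s$. Homogeneity gives $v(s')^{\pm1}v'\in U^2$. Since $U$ is symmetric and conjugation-invariant, $s^{-1}s'\in U^4$, a contradiction.

Let $\mathcal W_k$ be the set of words $w=i_1\cdots i_k$ with distinct letters from $\{1,\dots,N\}$. Put
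$$s_w=s_{i_1}\cdots s_{i_k},\qquad h_k=\sum_{w\in\mathcal W_k}\delta_{s_w}.$$
Then $h_k*\check h_m$ is the sum of the point masses at $s_ws_{w'}^{-1}$, over $(w,w')\in\mathcal W_k\times\mathcal W_m$. Assume $m\le k$ and $2(k+m)\le L$.

There are $O(N^{k+m-c})$ pairs in which $w$ and $w'$ share exactly $c$ letters. Suppose two such pairs have the same set of shared letters, and their values lie in one translate of $U$. By (R), they use the same set of letters altogether. Each translate of $U$ therefore receives $O(N^c)$ such pairs. By (5.3), their total contribution has $(q)$-norm
$$O(N^{(k+m-c)/q+c/p})=O(N^{k/q+m/p-(m-c)\kappa}).$$
Summing over $c<m$ gives the following estimate, with a constant depending only on $k$ and $m$.

**(E)** *The pairs in which $w'$ has a letter absent from $w$ contribute $O(N^{k/q+m/p-\kappa})$ to $h_k*\check h_m$ in $(q)$-norm.*

### 5.4. Proof of Lemma 5 when $B$ is noncompact

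Let $V$ be an invariant neighbourhood. We first find a sequence $(t_i)$ in $B$ such that, for $i\ne j$,
$$Qt_i\cap Qt_j=\emptyset,\qquad t_i^{-1}t_j\notin U^4,\qquad t_it_jt_i^{-1}t_j^{-1}\in V.$$
Suppose $t_1,\dots,t_n$ have been chosen. Their conjugacy classes are relatively compact. Hence $B$ splits into finitely many sets such that
$$(rt_ir^{-1})(r't_ir'^{-1})^{-1}\in V\qquad(i\le n)$$
whenever $r,r'$ lie in the same set. One of these sets is not relatively compact. Fix $r'$ in it, take $r$ in it sufficiently far out, and put $t_{n+1}=r'^{-1}r$. Conjugating the last display by $r'^{-1}$ gives the commutator condition.

Fix $m\ge1$ and pass to a subsequence satisfying (R) with $L=4m+2$. Put
$$\alpha=N^{-1/p}h_1,\qquad\beta=N^{-1/q}h_1,\qquad\gamma=N^{-1/q}J^{-1}h_{m+1},\qquad\zeta=h_m,$$
where $J=(m+1)!\,m!\binom{N-1}{m}\sim(m+1)!\,N^m$.

Property (a) holds. Both quantities in (b) are $O(N^{-\kappa})$, by (5.3) and by (E) applied to $h_1*\check h_1$. By (R) and (5.3), $\|h_k\|_{(r)}\le N^{k/r}(k!)^{1-1/r}$ for $k\le m+1$. Consequently
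$$\|\gamma\|_{(q)}\|\zeta\|_{(p)}\le(1+o(1))(m+1)^{-1/q}.$$

For each $i$, exactly $J$ pairs in $\mathcal W_{m+1}\times\mathcal W_m$ have the property that $w$ is a rearrangement of $iw'$. The rearrangement takes at most $m^2$ adjacent transpositions, so $s_ws_{w'}^{-1}\in V^{m^2}s_i$. All other pairs are covered by (E). Hence
$$\|b_1*(\beta-\gamma*\check\zeta)\|_q\le O(N^{-\kappa})+m^2N^{1/p}\sup_{t\in V}\|b_1*\delta_t-b_1\|_q .$$
The implied constants do not depend on $V$. Since $b_1$ is right $H$-invariant, a suitable $V$ makes the supremum arbitrarily small. Choosing first $m$, then $N$, and then $V$ gives (b) and (c). ∎

### 5.5. Proof of Lemma 5 when $B$ is compact

Now $U=B$, and $\Gamma=G/U$ is an infinite discrete group in which every nontrivial conjugacy class is infinite. By B. H. Neumann's lemma [13], a group is not a finite union of cosets of subgroups of infinite index. Applied to centralizers and the trivial subgroup, this gives:

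**(N)** *For every finite $D\subset\Gamma$, infinitely many $t\in\Gamma$ satisfy $t(D\setminus\{e\})t^{-1}\cap D=\emptyset$.*

If $t$ satisfies this condition, so does $t^{-1}$.

**Step 1: choosing the letters.** Fix $n$ and put $L=6n$. Choose $t_i\in G$ inductively. Let $D_i\subset\Gamma$ be the set of values of words of length at most $L$ in the earlier $t_j^{\pm1}$. Require that $t_iU$ lie outside $D_i$ and satisfy the condition in (N) for $D_i$. Then:

**(F)** *A nonempty reduced word of length at most $L$, in which each symbol $t_i$ and each symbol $t_i^{-1}$ occurs at most once, is nontrivial in $\Gamma$.*

Indeed, use induction on the length, and let $i$ be the largest index in a word that is trivial in $\Gamma$. If $i$ occurs once, then $t_iU\in D_i$, which is false. Otherwise the word is $v_1t_i^{\pm1}v_2t_i^{\mp1}v_3$, where $v_2$ is nontrivial by induction. This contradicts the condition in (N).

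Pass to a subsequence $(s_i)$ that also satisfies (R). By (F), the elements $s_w$, for $w\in\mathcal W_1\cup\dots\cup\mathcal W_{2n}$, lie in distinct cosets of $U$.

**Step 2: an asymptotic identity.** For $1\le m\le n<k\le2n$, we claim that
$$N^{-k/q-m/p}h_k*\check h_m=N^{-(k-m)/q}h_{k-m}+o(1) \tag{5.4}$$
in $(q)$-norm as $N\to\infty$.

The pairs in which $w'$ is a terminal segment of $w$ contribute $(1+o(1))N^mh_{k-m}$ to $h_k*\check h_m$. By (E), it remains to consider the pairs in which every letter of $w'$ occurs in $w$, but $w'$ is not a terminal segment. There are $O(N^k)$ of these. Suppose that $M$ of them have the same value in $\Gamma$.

For any two of these $M$ pairs, either $w_1'$ shares a letter with $w_2$, or $w_2'$ shares a letter with $w_1$. Otherwise (F) applies to the reduced form of $w_1w_1'^{-1}w_2'w_2^{-1}$, and gives
$$w_1w_1'^{-1}=w_2w_2'^{-1}$$
in the free group. This is impossible: the reduced left side contains the inverse of a letter of $w_1'$, and that letter is absent from the right side.

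Among our $M$ pairs, $w'$ determines $w$. At most $kmN^{m-1}$ words of $\mathcal W_m$ share a letter with a given $w$. Counting ordered couples of pairs gives $M^2\le2M\,kmN^{m-1}$. By (5.3), the pairs under consideration contribute $O(N^{k/q+(m-1)/p})$. This proves (5.4).

**Step 3: a factorization with small norms.** Put
$$\gamma_0=\sum_{k=n+1}^{2n}N^{-k/q}h_k,\qquad\zeta=\sum_{m=1}^nN^{-m/p}h_m,\qquad\nu_0=\sum_{j=1}^{2n-1}(n-|n-j|)N^{-j/q}h_j .$$
Then $\|\gamma_0\|_{(q)}\|\zeta\|_{(p)}\le n$, and $\gamma_0*\check\zeta=\nu_0+o(1)$ by (5.4). The coefficients $n-|n-j|$ have sum $n^2$, so Hölder's inequality gives $\|\nu_0\|_{\ell^q}\ge n^{1+1/q}/2$ for large $N$.

Divide $\nu_0$ and $\gamma_0$ by $\|\nu_0\|_{\ell^q}$, and call the results $\nu$ and $\gamma_1$. Taking $n$ and then $N$ large makes both
$$\|\gamma_1\|_{(q)}\|\zeta\|_{(p)}\quad\text{and}\quad\|\nu-\gamma_1*\check\zeta\|_{(q)} \tag{5.5}$$
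arbitrarily small. The support $K_0$ of $\nu\ge0$ meets each coset of $U$ at most once. The pointwise power $\nu'=\nu^{q-1}$ satisfies $\|\nu'\|_{\ell^p}=\sum_t\nu(t)\nu'(t)=1$.

**Step 4: spreading out.** Let $K_1$ be the union of the supports of $\nu$, $\gamma_1$ and $\gamma_1*\check\zeta$. Choose $r_1,\dots,r_R\in G$ inductively so that the sets $r_iK_1U$ are disjoint. Require also that, modulo $U$, the elements
$$r_it\,t'^{-1}r_j^{-1},\qquad t,t'\in K_0,\quad(i,t)\ne(j,t'), \tag{5.6}$$
with $\max(i,j)=l$ avoid $Q^{-1}Q$ and all elements (5.6) with a smaller maximum. For $i=j=l$ this is possible by (N). The remaining conditions exclude only finitely many cosets $r_lU$.

With $\tau=\sum_i\delta_{r_i}$, put
$$\alpha=R^{-1/p}\tau*\nu',\qquad\beta=R^{-1/q}\tau*\nu,\qquad\gamma=R^{-1/q}\tau*\gamma_1.$$
Then (a) holds. By disjointness, $\|\gamma\|_{(q)}\|\zeta\|_{(p)}$ and $\|\beta-\gamma*\check\zeta\|_{(q)}$ equal the quantities (5.5). Together with (5.2), this gives (c).

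Each coset of $U$ contains at most $2|K_0|^2$ of the elements (5.6), counted with multiplicity. Indeed, the coset determines $l$. Once we specify $t$, $t'$ and which of $i,j$ equals $l$, the other index is determined. By (5.3),
$$\|\beta*\check\alpha-\delta_e\|_{(q)}=O(R^{2/q-1}).$$
Also $\|\alpha\|_{(q)}\le R^{-\kappa}$. Thus (b) holds for large $R$. This proves Lemma 5 and Proposition 1. ∎

## 6. Infinite compact groups

To finish the proof of Theorem A, let $G$ be infinite and compact, with Haar probability measure. By symmetry, assume $p<2$. We find a summability condition that holds for every single convolution but fails for some element of $A_p(G)$.

There are invariant neighbourhoods $V$ of arbitrarily small measure satisfying $|V^2|\le C|V|$, with $C$ fixed. Indeed, by the Peter–Weyl theorem, $G$ has either a Lie quotient of positive dimension or finite quotients of unbounded order. In the first case, pull back small balls of a bi-invariant Riemannian metric. In the second, take the kernels.

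Put $v=|V|$ and $\phi=1_V/v$. For an irreducible representation $\pi$ of dimension $d_\pi$, we have $\widehat\phi(\pi)=\tau_\pi\,\mathrm{Id}$ with $-1\le\tau_\pi\le1$. Plancherel's theorem and Cauchy–Schwarz give
$$v\sum_\pi d_\pi^2\tau_\pi^2=1,\qquad v\sum_\pi d_\pi^2\tau_\pi^4=v\|\phi*\phi\|_2^2\ge\frac{v}{|V^2|}\ge\frac1C .$$
A fixed finite set of representations contributes only $O(v)$ to the second sum. We can therefore choose $V_l$ with $v_{l+1}\le v_l/2$, and disjoint finite sets $\Lambda_l\subset\widehat G$, such that
$$v_l\sum_{\pi\in\Lambda_l}d_\pi^2\tau_{l,\pi}^4\ge\frac1{2C}. \tag{6.1}$$
Using the trace norm, define continuous seminorms on $A_p(G)$ by
$$c_l(u)=v_l^{1/p-1/2}\sum_{\pi\in\Lambda_l}d_\pi|\tau_{l,\pi}|\,\|\widehat u(\pi)\|_{S^1}.$$
Let $1/r=1/p+1/2$, so that $r<1$.

**Single convolutions satisfy $\sum_l c_l(u)^r<\infty$.** Let $P_l$ be the Fourier projection onto $\Lambda_l$. By Cauchy–Schwarz,
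$$c_l([f,g])\le\|P_lg\|_2\cdot v_l^{1/p-1/2}\|\phi_l*\check f\|_2 .$$
The first factor is in $\ell^2$, because $g\in L^q\subset L^2$.

For the second factor, give the point $l\in\mathbb N$ mass $v_l$, and consider the sublinear map $Th(l)=v_l^{-1/2}\|\phi_l*h\|_2$. We have
$$Th(l)\le v_l^{-1}\|h\|_1,\qquad Th(l)\le v_l^{-1/2}\|h\|_2,\qquad \sum_{v_l<t}v_l\le2t.$$
Thus $T$ has weak types $(1,1)$ and $(2,2)$. By the Marcinkiewicz theorem it has strong type $(p,p)$, which says that the second factor is in $\ell^p$. Hölder's inequality proves the assertion.

**Some element of $A_p(G)$ violates this condition.** We use the inequality of Figà-Talamanca and Rider [8]; see also [5, §36]. It states that if the Fourier coefficients of a trigonometric polynomial $h$ are multiplied by independent Haar-distributed unitary matrices, then the resulting polynomial $h_W$ satisfies $\mathbb E\|h_W\|_q^q\le C_q^q\|h\|_2^q$.

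We can therefore choose unitaries $W_\pi$ such that the polynomials defined by
$$\widehat{g_l}(\pi)=v_l^{1/2}\tau_{l,\pi}W_\pi\quad(\pi\in\Lambda_l),\qquad \widehat{g_l}(\pi)=0\quad(\pi\notin\Lambda_l)$$
satisfy $\|g_l\|_q\le C_q$. The functions $f_l=v_l^{1/q}\phi_l$ have $\|f_l\|_p=1$. Since $1/r>1$,
$$u=\sum_{l\ge1}l^{-1/r}[f_l,g_l]$$
belongs to $A_p(G)$. By (6.1) and the disjointness of the $\Lambda_l$,
$$c_l(u)=l^{-1/r}v_l\sum_{\pi\in\Lambda_l}d_\pi^2|\tau_{l,\pi}|^3\ge\frac{l^{-1/r}}{2C}.$$
Hence $\sum_l c_l(u)^r=\infty$, and $u$ is not a single convolution. This completes the proof of Theorem A. ∎
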